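\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\title{On angles in sets of half dimension and Fourier decay on cones}
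\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We ask how large a subset of $\R^n$ must be in order to contain every angle. For $n \equiv 6 \pmod 8$ we prove that Hausdorff dimension greater than $n/2$ is enough. This is sharp, and it settles a question of M\'ath\'e with the optimal threshold in these dimensions. The estimate behind the proof also determines the decay rate of conical Fourier averages for a new range of exponents.
\end{abstract}

\section{Introduction}

A set $A \subset \R^n$ \emph{contains the angle $\alpha$} if there are distinct points $x,y,z \in A$ such that $y-x$ and $z-x$ make the angle $\alpha$. Keleti asked how large a set can be if it misses a prescribed angle. Following Harangi \emph{et al.} \cite{HKK}, we write
$$C(n,\alpha) := \sup\{\Hd A : A \subset \R^n \text{ is analytic and does not contain the angle } \alpha\}.$$

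Two examples indicate what to expect. A sphere has no three collinear points, so $C(n,\alpha) \geq n-1$ for $\alpha \in \{0,\pi\}$. The second obstruction is arithmetic. Inner products of lattice vectors take few values, and M\'ath\'e \cite{Ma} used this to construct a compact set of dimension $n/2$ with no right angle.

It is shown in \cite{HKK} that $C(n,\alpha) \leq n-1$ for every $\alpha$, and that $C(n,\pi/2) \leq \lceil n/2 \rceil$. For angles other than $\pi/2$, we know of no better upper bound than $n-1$ in the literature. Lower bounds $n/8$ in general, and $n/4$ for special angles, are in \cite{Ma,Fr}. The papers \cite{IMP,IP} ask when the set of angles has positive measure, which gives no information on any particular angle. In \cite[Question 9.2]{Ma}, M\'ath\'e asks: ``\emph{Is there a constant $C$ such that every Borel set $E \subset \R^n$ of Hausdorff dimension $n/2 + C$ contains every angle in $(0,\pi)$?}'' We find the exact threshold in infinitely many dimensions.

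\begin{theorem}\label{angles}
An analytic set $A \subset \R^n$ contains every angle in $(0,\pi)$ in each of the following cases:
\begin{itemize}
\item[(a)] $n \equiv 6 \pmod 8$ and $\Hd A > n/2$;
\item[(b)] $n \equiv 0 \pmod 4$ and $\Hd A > n/2 + 1/3$.
\end{itemize}
\end{theorem}

Together with M\'ath\'e's example, part (a) gives
$$\max_{0 < \alpha < \pi} C(n,\alpha) = \frac{n}{2}, \qquad n = 6, 14, 22, \ldots$$
We do not obtain the exact threshold for the other values of $n$. However, $\R^n$ embeds in some $\R^{n'}$ with $n' \leq n+3$ divisible by four, so the question as stated has a positive answer in every dimension:

\begin{corollary}
Every analytic set $A \subset \R^n$ with $\Hd A \geq n/2 + 2$ contains every angle in $(0,\pi)$.
\end{corollary}

The same method applies to a problem in Fourier analysis. Let $\sigma_\Gamma$ be the surface measure on the cone $\Gamma = \{(\xi',\xi_n) \in \R^n : 1 \leq |\xi'| = \xi_n \leq 2\}$. Let $\beta_n(s)$ be the supremum of the exponents $\beta$ for which
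$$\int_\Gamma |\widehat{\mu}(R\xi)|^2 \, d\sigma_\Gamma(\xi) \lesssim R^{-\beta} I_s(\mu), \qquad R \geq 1,$$
for all probability measures $\mu$ on the unit ball. Here $I_s$ is the $s$-energy. This exponent governs $L^2$ estimates for the wave equation on fractal sets. Erdo\u{g}an \cite{Er} computed $\beta_3$, and Cho, Ham and Lee \cite{CHL} computed $\beta_4$. For $n \geq 5$, as far as we know, $\beta_n(s)$ was only known for $s \leq n/2 - 1$ and for $s \geq n-1$. At $s = n/2$, the estimates of \cite{CHL} and of Harris \cite{Ha} give the lower bound $(n-1)/2$. Put
$$g_n := \dist\big(\tfrac{n-2}{4}, 2\Z\big).$$
Thus $g_n = 1$ if $n \equiv 6$, $g_n = 3/4$ if $n \equiv 5, 7$, and $g_n = 1/2$ if $n \equiv 0, 4 \pmod 8$.

\begin{theorem}\label{cones}
If $n \geq 3$ and $|s - n/2| < 1$, then
$$\beta_n(s) \geq \min\Big\{s, \ \frac{n}{2}, \ \frac{s}{2} + \frac{n}{4} + g_n - 1\Big\}.$$
Moreover, $\beta_n(s) = s$ if $n \equiv 6 \pmod 8$ and $0 < s \leq n/2$, and also if $n \equiv 5,7 \pmod 8$ and $0 < s \leq (n-1)/2$. Finally, $\beta_5(s) = 1 + s/2$ for $2 \leq s \leq 3$.
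\end{theorem}

The method behind both theorems resembles an argument in the work of Fraser, Orponen and Sahlsten \cite{FOS}. A graph is a set that spans no vertical direction. To bound its Fourier dimension, they use an inequality from \cite{Or} that controls the energy of vertical slices by $\int |\xi_2|^{s-2}|\widehat{\mu}(\xi)|^2 \, d\xi$. In effect, one places a homogeneous kernel on the forbidden directions and reads its energy on the Fourier side. In our setting, the forbidden directions form a circular cone. The Fourier transform of the kernel then changes sign. We exploit this through a one-sided bound, in the spirit of the cosine polynomial used in \cite{FOS} for typical graphs.

To state the outcome, fix $t$ and associate with $\mu$ two measures on $\Sph^{n-1}$:
\begin{align*}
\int f \, d\nu^\mu &:= \iint f\Big(\frac{y-x}{|y-x|}\Big) \frac{d\mu(x) \, d\mu(y)}{|x-y|^t}, \\
\int f \, dm^\mu &:= \int f\Big(\frac{\xi}{|\xi|}\Big) |\widehat{\mu}(\xi)|^2 |\xi|^{t-n} \, d\xi.
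\end{align*}
For unit vectors $u$ and $v$, let $p(u,v) := |\cot \angle(u,v)|$.

\begin{proposition}\label{slab}
Let $n \geq 3$, $|t - n/2| < 1$ and $a := n/2 + 1 - t$. Suppose that
\begin{equation}\label{range}
0 < b \leq 1, \qquad 1 < a + b < 2, \qquad b < g_n + \frac{1-a}{2}.
\end{equation}
Then, for all compactly supported $\mu$, all $u \in \Sph^{n-1}$ and $0 < \rho < 1$,
\begin{align}
\nu^\mu\{v : |p(u,v) - p_0| \leq \rho\} &\lesssim \rho^{b} I_t(\mu), \label{phys} \\
m^\mu\{v : |p(u,v)^{-1} - p_0| \leq \rho\} &\lesssim \rho^{a+b-1} I_t(\mu), \label{freq}
\end{align}
uniformly for $p_0$ in compact subsets of $(0,\infty)$.
\end{proposition}

The proof is a linear programming bound of the kind introduced by Delsarte \cite{De}. In vector spaces over finite fields, the sign of a Gauss sum plays a similar role for the sphere of radius zero, see \cite{IKLPS}. Theorem \ref{angles} also relies on Ren's radial projection theorem \cite{Ren}, and our handling of heavy plates follows \cite{Ren,DORZ}. Section \ref{last} discusses what remains open.

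\section{Notation}

We write $\cP(X)$ for the Borel probability measures on $X$, $\|\nu\|$ for the total mass of $\nu$, and $B(x,r)$ for open balls. The normalised surface measure on $\Sph^{n-1}$ is $\sigma$. With $e(\tau) = e^{2\pi i \tau}$, we set
$$\widehat{\mu}(\xi) = \int e(-x \cdot \xi) \, d\mu(x), \qquad I_t(\mu) = \iint |x-y|^{-t} \, d\mu(x) \, d\mu(y).$$
The notation $X \lesssim Y$ means $X \leq CY$, where $C$ may depend on $n$ and on parameters that have been fixed. For a function $\Psi$ on $\R$ we put $\Psi_R(\tau) = R\Psi(R\tau)$. An \emph{$(r,j)$-plate} is the $r$-neighbourhood of an affine $j$-plane, and an \emph{$r$-tube} is an $(r,1)$-plate.

Let $0 < t < n$, and let $K$ be even, homogeneous of degree $-t$, and smooth away from the origin. Then $\widehat{K}$ is homogeneous of degree $t-n$ and smooth away from the origin. If $I_t(\mu) < \infty$, mollifying $\mu$ and using dominated convergence in Parseval's formula gives
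\begin{equation}\label{parseval}
\int_{\Sph^{n-1}} K \, d\nu^\mu = \int_{\Sph^{n-1}} \widehat{K} \, dm^\mu.
\end{equation}
In particular, $\|m^\mu\|$ is a constant multiple of $\|\nu^\mu\| = I_t(\mu)$.

For measures $\nu,\nu'$ on $\Sph^{n-1}$, we denote by $D(\nu,\nu')$ the image of $\nu \times \nu'$ under $(u,v) \mapsto u \cdot v$.

\section{Proofs}

\subsection{Proof of Proposition \ref{slab}}

We may assume that $u = e_n$, $I_t(\mu) < \infty$, and $\rho$ is small. For a real smooth function $Y$ supported in $[0.9p_0, 1.1p_0]$, define
$$K_Y(x) := |x'|^{-t} \, Y\big(|x_n|/|x'|\big), \qquad x = (x',x_n).$$

\begin{lemma}\label{kernel}
Write $q = |\xi'|/|\xi_n|$ and $\phi = \pi(n-2)/4$. If $q \notin [p_0/2, 2p_0]$, then $|\widehat{K_Y}(\xi)| \lesssim \|Y\|_1 |\xi|^{t-n}$. If $q \in [p_0/2,2p_0]$ and $|\xi_n| = 1$, then
\begin{align*}
\widehat{K_Y}(\xi) = {} & 4q^{-(n-2)/2} \Rea \int_0^\infty r^{a-1} \cos(2\pi rq - \phi) \widehat{Y}(r) \, dr \\
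& + O\Big(\|Y\|_1 + \int_1^\infty r^{a-2}|\widehat{Y}(r)| \, dr\Big).
\end{align*}
\end{lemma}

We deduce the proposition first. The plan is to choose $Y \geq 0$ so that the singular part of $\widehat{K_Y}$ is negative. We have $\dist(\phi, \pi + 2\pi\Z) = (1-g_n)\pi$, and the last condition in \eqref{range} says that $1 - g_n < (1-b)/2 + (2-a-b)/2$. Hence there is $\psi \in \R$ with
\begin{equation}\label{psi}
|\psi| \leq \frac{(1-b)\pi}{2}, \qquad \dist(\psi - \phi, \pi + 2\pi\Z) < \frac{(2-a-b)\pi}{2}.
\end{equation}
Let $0 \leq \chi \leq 1$ be smooth, equal to one near the origin, and supported in $[-p_0/10,p_0/10]$. Set
$$Y(p_0 + p) := \chi(p) \Rea\big(e^{i\psi}(\rho - ip)^{-b}\big).$$
By the first part of \eqref{psi}, $Y \geq 0$ everywhere, and $Y \gtrsim \rho^{-b}$ on $[p_0 - \rho, p_0 + \rho]$. Also $\|Y\|_1 \lesssim 1$. (If $b = 1$, then $\psi = 0$, and $Y$ is a truncated Poisson kernel.)

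We use the identity
\begin{equation}\label{gamma}
\int_0^\infty r^{\lambda - 1} e^{-2\pi \rho r} e(rp) \, dr = \frac{\Gamma(\lambda)}{(2\pi)^\lambda} (\rho - ip)^{-\lambda}, \qquad \lambda > 0.
\end{equation}
The function $h(r) = r^{b-1}e^{-2\pi\rho r}$ satisfies $|h'(r)| \lesssim r^{b-2}$ uniformly in $\rho$, and $\widehat{\chi}$ is a Schwartz function with integral one. So \eqref{gamma} with $\lambda = b$ gives
$$\widehat{Y}(r) = c_b e^{i\psi} h(r) e(-p_0 r) + O(r^{b-2}), \qquad r \geq 1,$$
where $c_b > 0$. Insert this in Lemma \ref{kernel}. The errors are bounded because $a + b < 2$, and the range $0 < r < 1$ contributes $O(1)$ because $a > 0$ and $a + b > 1$. Now expand the cosine and use \eqref{gamma} with $\lambda = a+b-1$. The term with frequency $q + p_0$ is bounded. For $q \in [p_0/2,2p_0]$ and $|\xi_n| = 1$ we are left with
$$\widehat{K_Y}(\xi) = c\, q^{-(n-2)/2} \Rea\Big(e^{i(\psi - \phi)}\big(\rho - i(q-p_0)\big)^{1-a-b}\Big) + O(1), \qquad c > 0.$$
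The argument of the complex power is at most $(a+b-1)\pi/2$ in absolute value. By the second part of \eqref{psi}, the real part is therefore at most a negative constant times $|\rho - i(q-p_0)|^{1-a-b}$. Consequently, on the whole unit sphere,
$$\widehat{K_Y} \leq C - c'\rho^{1-a-b} \mathbf{1}_{\{|q - p_0| \leq \rho\}}$$
with $c' > 0$. By \eqref{parseval},
$$\int K_Y \, d\nu^\mu + c'\rho^{1-a-b} \, m^\mu\{|q - p_0| \leq \rho\} \lesssim I_t(\mu).$$
Both terms on the left are non-negative, so \eqref{phys} and \eqref{freq} follow.

\begin{proof}[Proof of Lemma \ref{kernel}]
Decompose $K_Y$ smoothly into dyadic pieces. The piece at unit scale is a superposition, with weight $Y(p) \, dp$, of smooth densities on truncated cones $|x_n| = p|x'|$. The normals of such a cone have $q = p$. If $q \notin [p_0/2,2p_0]$, non-stationary phase bounds the Fourier transform of this piece by $C\|Y\|_1(1 + |\xi|)^{-n}$. Summing over the scales gives
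$$|\widehat{K_Y}(\xi)| \lesssim \|Y\|_1 \sum_{j \in \Z} 2^{j(n-t)}(1 + 2^j|\xi|)^{-n} \lesssim \|Y\|_1|\xi|^{t-n}.$$

For the second claim, write $x = (r\theta, rp)$ with $\theta \in \Sph^{n-2}$ and $p \in \R$. Let $J(|\cdot|)$ be the Fourier transform of the surface measure on $\Sph^{n-2}$. For $|\xi_n| = 1$ we get
$$\widehat{K_Y}(\xi) = 2\int_0^\infty r^{n-1-t} J(rq) \Rea \widehat{Y}(r) \, dr.$$
This is justified by truncating in $r$, since $\widehat{Y}$ decays rapidly. The range $r \leq 1$ contributes $O(\|Y\|_1)$, both here and in the claimed main term. For $r \geq 1$ use the Bessel asymptotics
$$J(y) = 2y^{-(n-2)/2}\cos(2\pi y - \phi) + O(y^{-n/2}),$$
and note that $n - 1 - t - (n-2)/2 = a - 1$.
\end{proof}

\subsection{Proof of Theorem \ref{angles}}

Write $n = 2k$. The right angle is covered by \cite[Theorem 2.4]{HKK}, so we fix $\alpha \neq \pi/2$ and put $\tau_0 = \cos\alpha$. Let $I$ be a short compact interval centred at $\tau_0$ with $5I \subset (-1,1) \setminus \{0\}$. Choose exponents
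$$k < t < s < \min\{\Hd A, k+1\}.$$
In case (b) we also require $k + 1/3 < t < k + 1/2$.

There is a compact set $E \subset A$ such that $\mu_0 := \cH^s|_E$ is non-zero and satisfies $\mu_0(B(x,r)) \leq C_1r^s$ for all balls, see \cite[2.10.48]{Fe} and \cite[Theorem 5.4]{Fa}. Let $\cC$ be the class of measures $\mu \in \cP(B(0,1))$ with $\mu(B(x,r)) \leq 4C_1r^s$ for all balls. For $\mu \in \cC$ and a Borel set $G \subset \R^n \times \R^n$, define
$$\int f \, d\nu_x^{\mu,G} := \int f\Big(\frac{y-x}{|y-x|}\Big) \frac{\mathbf{1}_G(x,y)}{|x-y|^t} \, d\mu(y), \qquad \nu^{\mu,G} := \int \nu_x^{\mu,G} \, d\mu(x).$$
Since $t < s$, all these measures have mass at most some constant $M_0$. We call $G$ \emph{$\eta$-full for $\mu$} if $\|\nu^\mu - \nu^{\mu,G}\| \leq \eta$.

We need two facts. The first says that angles near $\alpha$ remain plentiful after any small set of pairs is deleted. The second says that a suitable deletion makes the distribution of angles continuous. It is essential that $\eta$ in the first statement does not depend on the resolution at which the angles are measured.

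\begin{proposition}\label{plenty}
There are $\eta, c_0 > 0$ such that
$$D(\nu^{\mu,G},\nu^{\mu',G'}) \geq c_0\cL^1 \quad \text{on } I$$
whenever $\mu,\mu' \in \cC$, and $G,G'$ are $\eta$-full for $\mu,\mu'$ respectively.
\end{proposition}

\begin{proposition}\label{regular}
For every $\eta > 0$ there is $d > 0$ with the following property. Each $\mu \in \cC$ has an $\eta$-full set $G_\mu \subset \{(x,y) : |x-y| \geq d\}$ such that the measures
$$D\big(\nu_x^{\mu,G_\mu}, \nu_{x'}^{\mu',G_{\mu'}}\big), \qquad \mu,\mu' \in \cC, \quad x,x' \in \R^n,$$
have densities on $I$, and these densities form an equicontinuous family.
\end{proposition}

Assume these for now, with $\eta$ and $c_0$ from Proposition \ref{plenty}, and suppose that $E$ does not contain the angle $\alpha$. Proposition \ref{plenty} concerns two unrelated segments. We give them a common endpoint by placing them at very different scales.

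Let $F$ be a Borel subset of a ball of radius $r$, with $\mu_0(F) \geq r^s/4$. Map the ball homothetically onto $B(0,1)$. The normalised image $\mu$ of $\mu_0|_F$ belongs to $\cC$. Write $\nu^F := \nu^{\mu,G_\mu}$, and for $x \in F$ write $\nu_x^F$ for the corresponding pinned measure at the image of $x$. Then $\nu^F$ is the $\mu_0$-average of $\nu_x^F$ over $F$. Moreover, $\nu_x^F$ is supported on the compact set of directions from $x$ to $E \setminus B(x,dr)$. So if $x \in E \cap F \cap F'$, the measure $D(\nu_x^F,\nu_x^{F'})$ vanishes near $\tau_0$.

Let $\zeta \geq 0$ be a smooth function with integral one, supported in a small neighbourhood of $\tau_0$, and put
$$\langle \nu,\nu' \rangle := \iint \zeta(u \cdot v) \, d\nu(u) \, d\nu'(v), \qquad \epsilon_0 := c_0/5.$$
If the neighbourhood is small enough, the two propositions give
\begin{equation}\label{clash}
\langle \nu^F,\nu^{F'} \rangle \geq 5\epsilon_0, \qquad \langle \nu_x^F,\nu_x^{F'} \rangle \leq \epsilon_0 \quad (x \in E \cap F \cap F')
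\end{equation}
for all admissible $F$ and $F'$.

The functions $\int \zeta(u \cdot v) \, d\nu(u)$, with $\|\nu\| \leq M_0$, form a totally bounded subset of $C(\Sph^{n-1})$. Partition it into finitely many Borel sets of diameter at most $\epsilon_0/M_0$, and call the part determined by $\nu$ the \emph{colour} of $\nu$. If $\|\nu'\| \leq M_0$, then replacing $\nu$ by a measure of the same colour changes $\langle \nu,\nu' \rangle$ by at most $\epsilon_0$.

Call a ball $B$ of radius $r$ \emph{dense} if $\mu_0(B) \geq r^s/2$, and give it the colour of $\nu^B$. By \cite[Theorem 6.2]{Mat}, $\mu_0$ almost every point is the centre of arbitrarily small dense balls. So there is a dense ball $B_*$ for which the $G_\delta$ set
$$F_* := \{x \in E : x \text{ lies in arbitrarily small dense balls with the colour of } B_*\}$$
has positive measure. By the density theorem \cite[Corollary 2.14]{Mat}, there is a ball $B_0$, of radius $r_0$ say, such that $F := F_* \cap B_0$ has measure at least $r_0^s/4$.

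The first inequality in \eqref{clash} shows that $\langle \nu_x^F,\nu^{B_*} \rangle \geq 5\epsilon_0$ on a subset of $F$ of positive measure. Pass to a further subset $F_1$ of positive measure on which $\nu_x^F$ has constant colour, and let $x_0 \in F_1$ be a $\mu_0$-density point of $F_1$. There are dense balls $B \ni x_0$ with the colour of $B_*$ and with arbitrarily small radius $r$. For these,
$$\mu_0(B \setminus F_1) \leq \mu_0(B(x_0,2r) \setminus F_1) = o(r^s) = o(\mu_0(B)).$$
Hence, if $r$ is small enough,
\begin{align*}
\frac{1}{\mu_0(B)}\int_{B \cap F_1} \langle \nu_x^F,\nu_x^B \rangle \, d\mu_0(x) &\geq \frac{1}{\mu_0(B)}\int_{B \cap F_1} \langle \nu_{x_0}^F,\nu_x^B \rangle \, d\mu_0(x) - \epsilon_0 \\
&\geq \langle \nu_{x_0}^F,\nu^B \rangle - 2\epsilon_0 \geq \langle \nu_{x_0}^F,\nu^{B_*} \rangle - 3\epsilon_0 \geq 2\epsilon_0.
\end{align*}
This contradicts the second inequality in \eqref{clash}. It remains to prove the two propositions.

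\begin{proof}[Proof of Proposition \ref{plenty}]
We first treat the case with no deletions. Let $H$ be a spherical harmonic of even degree $j$. By Bochner's formula \cite[Theorem IV.4.1]{SW} and \eqref{parseval},
$$\int H \, d\nu^\mu = (-1)^{j/2}\Lambda_j \int H \, dm^\mu, \qquad \Lambda_j = \pi^{t-n/2}\,\frac{\Gamma((j+n-t)/2)}{\Gamma((j+t)/2)}.$$
Since $t > n/2$, the beta integral gives $\Lambda_j = \int_0^1 r^j \, d\varpi(r)$, where $\varpi$ is a positive multiple of the finite measure $r^{n-t-1}(1-r^2)^{t-n/2-1} \, dr$.

Let $P_r$ be the Poisson operator on the sphere, which multiplies harmonics of degree $j$ by $r^j$. Set $\widetilde{m}^\mu := \int P_r m^\mu \, d\varpi(r)$. The Poisson kernel is at least $2^{-n}(1-r)$, and $\|m^\mu\| \gtrsim 1$, so $\widetilde{m}^\mu \gtrsim \sigma$.

The measures $\nu^\mu$ and $\widetilde{m}^\mu$ are even, and their components of degree $j$ agree up to the sign $(-1)^{j/2}$. Expand a polynomial in $u \cdot v$ into zonal harmonics and integrate it against $\nu^\mu \times \nu^{\mu'}$. Each sign occurs twice and cancels. Therefore
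\begin{equation}\label{lower}
D(\nu^\mu,\nu^{\mu'}) = D(\widetilde{m}^\mu,\widetilde{m}^{\mu'}) \gtrsim D(\sigma,\sigma) \gtrsim \cL^1 \quad \text{on } I.
\end{equation}

By \eqref{lower} and symmetry, it now suffices to find $\kappa > 0$ such that
\begin{equation}\label{upper}
D(\nu,\nu^{\mu'}) \lesssim \eta^{\kappa}\cL^1 \quad \text{on } I, \qquad \text{whenever } 0 \leq \nu \leq \nu^\mu \text{ and } \|\nu\| \leq \eta.
\end{equation}
Observe that $p(u,v)$ is a bi-Lipschitz function of $u \cdot v \in I$, and that $0 < a < 1$.

In case (a) we have $g_n = 1$, so $b = 1$ satisfies \eqref{range}. By \eqref{phys}, $\nu^{\mu'}\{v : u \cdot v \in J\} \lesssim |J|$ for every $u$ and every interval $J \subset I$. Integrating in $u$ gives \eqref{upper} with $\kappa = 1$.

In case (b) we have $g_n = 1/2$ and $1/2 < a < 2/3$. Any $b$ with $a < b < 1 - a/2$ satisfies \eqref{range}. Let $Y \geq 0$ be smooth and supported near $|\cot\alpha|$. The integrals $\int_0^L r^{a-1}e(r\theta) \, dr$ are $O(|\theta|^{-a})$ uniformly in $L$. So Lemma \ref{kernel}, with axis $u$, and \eqref{parseval} give
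$$\int Y(p(u,v)) \, d\nu^{\mu'}(v) \lesssim \iint Y(z)\big(1 + |p(u,\xi)^{-1} - z|^{-a}\big) \, dz \, dm^{\mu'}(\xi).$$
For fixed $\xi$ and $z$, the estimate \eqref{phys} with axis $\xi$ and $p_0 = 1/z$ shows that
$$\nu\{u : |p(u,\xi)^{-1} - z| \leq \rho\} \lesssim \min\{\eta,\rho^b\}.$$
Hence $\iint Y(p(u,v)) \, d\nu(u) \, d\nu^{\mu'}(v) \lesssim \eta^{1-a/b}\|Y\|_1$, which gives \eqref{upper}.
\end{proof}

For Proposition \ref{regular} we isolate a class of measures on the sphere. It depends on two small parameters $0 < \epsilon \ll \omega \ll 1$. We choose $\omega$ small in terms of $n$, and then $\epsilon$ small in terms of $n$, $s$ and $\omega$.

\begin{definition}
A measure $\nu$ on $\Sph^{n-1}$ is \emph{$M$-tame} if the following hold for every dyadic $\delta \leq 1$.
\begin{itemize}
\item[(i)] Every ball of radius $\delta$ has $\nu$-measure at most $M\delta^{k-\epsilon}$.
\item[(ii)] We can write $\nu = \nu_0 + \nu_1 + \dots + \nu_L$ as a sum of positive measures, with $L \leq M\delta^{-\epsilon}$. Every ball of radius $\delta$ has $\nu_0$-measure at most $M\delta^{k + (s-k)\omega/4}$. Each $\nu_i$ with $i \geq 1$ is supported within distance $M\delta^{1-2\omega}$ of a linear subspace of dimension $k+1$.
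\end{itemize}
\end{definition}

Proposition \ref{regular} follows at once from Lemmas \ref{prune} and \ref{decay}.

\begin{lemma}\label{prune}
For every $\eta > 0$ there are $d,M > 0$ such that each $\mu \in \cC$ has an $\eta$-full set $G \subset \{|x-y| \geq d\}$ for which every $\nu_x^{\mu,G}$ is $M$-tame.
\end{lemma}

\begin{proof}
We use the following theorem of Ren \cite[Theorem 1.13]{Ren}. \emph{Let $1 \leq j \leq n-1$ be an integer and $j - 1 < s_1 < s_2 \leq j$. There are $N$ and $Q_0$, and for each $\epsilon > 0$ a number $\eta_1(\epsilon) > 0$, with the following property. Let $\mu_1,\mu_2$ be measures of mass at most one, carried by sets $E_1,E_2 \subset B(0,1)$ at distance comparable to one, with $\mu_i(B(x,r)) \lesssim r^{s_2}$. Let $r_0 \leq 1$ and $Q \geq Q_0$. Let $\mathcal{A}$ be the set of pairs in $E_1 \times E_2$ lying in a common $(r_0,j)$-plate of mass at least $1/Q$. Then there is a set $\mathcal{B}$ with $(\mu_1 \times \mu_2)(\mathcal{B}) \lesssim Q^{-\eta_1(\epsilon)}$ such that
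$$\mu_2\{y \in T : (x,y) \notin \mathcal{A} \cup \mathcal{B}\} \lesssim Q^N r^{s_1} r_0^{-(s_1 - j + 1 + N\epsilon)}$$
for all $x \in E_1$ and all $r$-tubes $T$ through $x$.}

Deleting the pairs with $|x-y| < d$ removes mass $O(d^{s-t})$ from $\nu^\mu$. Fix $d$ so that this is at most $\eta/3$. The other pairs are covered by a bounded number of products of Whitney cubes. We apply Ren's theorem to each product after rescaling, and allow constants to depend on $d$. For fixed $x$, the points $y \in B(0,1)$ whose direction lies in a given $\delta$-ball belong to an $O(\delta)$-tube through $x$. We also use the bound
\begin{equation}\label{kplate}
\mu(P) \lesssim w^{s-k} \quad \text{for every } (w,k)\text{-plate } P.
\end{equation}

First take $j = s_2 = k$ and $s_1 = k - \epsilon$. Let $Q$ be a constant so large that deleting the sets $\mathcal{B}$ costs at most $\eta/3$. By \eqref{kplate}, the sets $\mathcal{A}$ are empty if $r_0$ is a small enough constant. This gives (i).

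Next take $j = k+1$, $s_2 = s$ and $s_1 = (s+k)/2$. For each dyadic $\delta < \delta_0$, let $r_0 = \delta^{1-\omega}$ and $Q = \delta^{-\epsilon}$. If $\delta_0$ is small, deleting the sets $\mathcal{B}$ for all these $\delta$ costs at most $\eta/3$. Let $G$ be the set of pairs that remain. For each $x$, the points $y$ with $(x,y) \in G \setminus \mathcal{A}$ give an $O(\delta)$-tube through $x$ mass at most a constant times
$$\delta^{k + \omega(s-k)/2 - 2N\epsilon} \leq \delta^{k + \omega(s-k)/4}.$$

We still have to cover $\mathcal{A}$ by few plates. Each pair in $\mathcal{A}$ lies in a $(Cr_0,k+1)$-plate of $\mu$-measure at least $\delta^\epsilon$. Call such plates \emph{heavy}. Let $P_1,\ldots,P_L$ be a maximal family of heavy plates whose pairwise intersections have measure at most $\delta^{2\epsilon}/2$. Put $S = \sum \mu(P_i) \geq L\delta^\epsilon$. The Cauchy--Schwarz inequality gives $S^2 \leq S + S^2/2$, so $L \leq 2\delta^{-\epsilon}$.

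Every heavy plate $P$ meets some $P_i$ in measure greater than $\delta^{2\epsilon}/2$. Let $w$ be a small multiple of $\delta^{2\epsilon/(s-k)}$. By \eqref{kplate}, we can choose $k+2$ points of $P \cap P_i \cap B(0,1)$, each at distance at least $w$ from the affine span of the earlier ones. Project these points to the central plane of $P$. By Cramer's rule, every point of that plane in a bounded region is an affine combination of the projections, with coefficients $O(w^{-k-1})$. Hence $P \cap B(0,1)$ lies within distance $O(r_0w^{-k-1}) = O(\delta^{1-2\omega})$ of the central plane of $P_i$.

Let $P_i^*$ be the corresponding enlarged plate. Given $x$, assign $y$ to $\nu_i$ if $i$ is the first index with $x,y \in P_i^*$, and to $\nu_0$ if there is no such index. Since $|x-y| \geq d$, this gives (ii) for $\delta < \delta_0$. For $\delta \geq \delta_0$, take $L = 0$ and increase $M$.
\end{proof}

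\begin{lemma}\label{decay}
If $\nu$ and $\nu'$ are $M$-tame, then $D(\nu,\nu')$ has a H\"older continuous density on $I$. The exponent and the norm are bounded independently of $\nu$ and $\nu'$.
\end{lemma}

Fix $\Phi \in C_c^\infty(-1,1)$ with integral one and with vanishing moments of orders $1,\ldots,n$. Let $\Psi = \Phi_2 - \Phi$. For functions on the sphere, define
$$B_{R,\tau}(f,f') := \iint \Psi_R(\tau - u \cdot v) f(u)f'(v) \, d\sigma(u) \, d\sigma(v).$$
Condition (i) alone just fails to give decay in $R$. For the flat pieces in (ii), the missing gain comes from the next lemma, whose proof we postpone.

\begin{lemma}\label{flat}
There is an absolute constant $\kappa_0 > 0$ with the following property. Let $V,V' \subset \R^{2k}$ be subspaces of dimension $k+1$, and let $0 < w < 1/2$. Suppose that $|f|,|f'| \leq 1$ are supported in the $w$-neighbourhoods of $V,V'$ respectively. Then, for $\tau \in 3I$ and large $R$,
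$$|B_{R,\tau}(f,f')| \lesssim w^{2(k-1)}(\log w)^2 R^{-\kappa_0}.$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{decay}]
Write $D = D(\nu,\nu')$. It is enough to find $\kappa > 0$ such that
\begin{equation}\label{LP}
|\Psi_R * D(\tau)| \lesssim R^{-\kappa}, \qquad \tau \in 2I,
\end{equation}
for large dyadic $R$. Indeed, $\Phi_R * D$ then converges uniformly on $2I$ with error $O(R^{-\kappa})$. Since $\Phi_R * D$ is $O(R^2)$-Lipschitz, the limit is H\"older continuous with exponent $\kappa/(2+\kappa)$.

We start with the standard bound
\begin{equation}\label{L2}
|B_{R,\tau}(f,f')| \lesssim R^{1-k}\|f\|_2\|f'\|_2, \qquad \tau \in 3I.
\end{equation}
By the Funk--Hecke formula, the eigenvalue on harmonics of degree $j$ is a constant multiple of $\Psi_R * y_j(\tau)$. Here $y_j(z)$ is $(1-z^2)^{(n-3)/2}$ times the Gegenbauer polynomial normalised to equal one at $z = 1$. On $5I$ we have $|y_j^{(l)}| \lesssim (1+j)^{l+1-k}$, see \cite[(4.7.14) and (7.33.6)]{Sz}. For $j \geq R$ use this with $l = 0$. For $j < R$ use it with $l = n$, together with the vanishing moments of $\Psi$. In both cases the eigenvalue is $O(R^{1-k})$, which proves \eqref{L2}.

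Now let $\delta = 1/R$ and $\delta_1 = \delta^{1+\epsilon}$. Let $\lambda \leq \nu$ and $\lambda' \leq \nu'$ be positive measures. Denote by $m$ and $m'$ the largest masses that they give to $\delta$-balls. Convolve them in $\R^n$ with a smooth bump of integral one, supported in $B(0,\delta_1)$ and with many vanishing moments. Call the results $F$ and $F'$. Then $|F| \lesssim \delta_1^{-n}m$ and $\|F\|_1 \lesssim 1$, and similarly for $F'$.

The derivatives of order $l$ of $\Psi_R(\tau - u \cdot v)$ are $O(R^{l+1})$. So if the bump has more than $2/\epsilon$ vanishing moments, replacing $\lambda,\lambda'$ by $F,F'$ causes an error $O(R^{-1})$. In polar coordinates this gives
\begin{equation}\label{polar}
|\Psi_R * D(\lambda,\lambda')(\tau)| \lesssim R^{-1} + \iint \big|B_{R\ell\ell', \, \tau/(\ell\ell')}\big(F(\ell \, \cdot),F'(\ell' \, \cdot)\big)\big| \, d\ell \, d\ell',
\end{equation}
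where $\ell$ and $\ell'$ range over $[1-\delta_1,1+\delta_1]$. By \eqref{L2} and Cauchy--Schwarz, the integral is at most a constant times
\begin{equation}\label{generic}
R^{1-k}\delta_1\|F\|_2\|F'\|_2 \lesssim R^{1-k}\delta_1^{1-n}(mm')^{1/2} \leq R^{k+n\epsilon}(mm')^{1/2}.
\end{equation}

Decompose $\nu$ and $\nu'$ as in (ii), so that
$$D = D(\nu_0,\nu') + D(\nu - \nu_0,\nu_0') + \sum_{i,j \geq 1} D(\nu_i,\nu_j').$$
For the first two terms, \eqref{generic} is $O(R^{(n+1)\epsilon - (s-k)\omega/8})$. For each of the $O(R^{2\epsilon})$ other terms we apply Lemma \ref{flat} in \eqref{polar}, with $w$ a constant multiple of $\delta^{1-2\omega}$. Since $n = 2k$, the integral is at most a constant times
$$\big(\delta_1^{1-n}\delta^{k-\epsilon}w^{k-1}\log w\big)^2R^{-\kappa_0} \lesssim R^{C_n(\omega + \epsilon) - \kappa_0}.$$
By the choice of $\omega$ and $\epsilon$, all these contributions decay like a power of $R$. This proves \eqref{LP}.
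\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
The intersection $V \cap V'$ contains a $2$-plane $V_0$, which we identify with $\mathbb{C}$. Write
$$u = \big(\sqrt{1-r^2} \, e^{i\theta}, \, r\vartheta\big), \qquad r \in [0,1], \quad \theta \in [0,2\pi), \quad \vartheta \in \Sph^{n-3} \subset V_0^\perp.$$
Then $d\sigma$ is a multiple of $r^{n-3} \, dr \, d\theta \, d\vartheta$, and $\dist(u,V) = r\dist(\vartheta,V)$. On the support of $f$ we thus have
$$r^{n-3} \leq W(\vartheta) := \min\{1, w/\dist(\vartheta,V)\}^{n-3}.$$
The subspace $V \cap V_0^\perp$ has codimension $k-1 \leq n-3$ in $V_0^\perp$, so $\int W \, d\vartheta \lesssim w^{k-1}|\log w|$. Use primed coordinates for $v$, fix $\vartheta$ and $\vartheta'$, and put
$$\gamma = \vartheta \cdot \vartheta', \qquad P = \sqrt{(1-r^2)(1-r'^2)}, \qquad y = \tau - \gamma rr'.$$
It suffices to prove, uniformly for $|\gamma| \leq 1$ and $|g|,|g'| \leq 1$, that
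\begin{equation}\label{twosphere}
\Big|\int \Psi_R\big(y - P\cos(\theta - \theta')\big) g(r,\theta)g'(r',\theta') \, dr \, d\theta \, dr' \, d\theta'\Big| \lesssim R^{-\kappa_0}.
\end{equation}

Two polynomials in $(r,r')$ control this integral:
$$\Delta := P^2 - y^2, \qquad \Xi := \tau(1-\gamma^2)rr' - \gamma(1-\tau^2).$$
Since $\tau$ stays away from $0$ and $\pm 1$, one of the two coefficients of $\Xi$ is bounded below. So the set $\{|\Xi| \leq \lambda\}$ has area $O(\lambda^{1/2})$. We claim that also
\begin{equation}\label{integrable}
\int_0^1\int_0^1 |\Delta|^{-3/5} \, dr \, dr' \lesssim 1.
\end{equation}
Let $U = 1 - (1-\gamma^2)r'^2$. By Cauchy--Schwarz, $P + |\gamma|rr' \leq \sqrt{U}$. So if $U < \tau^2/4$, then $|\Delta| \geq \tau^2/4$. Otherwise we complete the square:
$$\Delta = -U\Big(r - \frac{\tau\gamma r'}{U}\Big)^2 + \frac{Z}{U}, \qquad Z := (1-r'^2)(U - \tau^2).$$
This gives $\int |\Delta|^{-3/5} \, dr \lesssim |Z|^{-1/10}$. As $Z$ is a polynomial in $r'$ of degree at most four, with $Z(0) = 1-\tau^2$, the integral $\int_0^1 |Z|^{-1/10} \, dr'$ is bounded. This proves \eqref{integrable}.

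Let $\lambda$ be a small negative power of $R$, and divide $[0,1]^2$ into squares whose side is a small multiple of $\lambda$. A square is \emph{good} if $|\Delta|,|\Xi| \geq 2\lambda$ at its centre, and \emph{bad} otherwise. By \eqref{integrable} and the bound for $\Xi$, the bad squares have total area $O(\lambda^{1/2})$. We also have
$$\int_0^{2\pi}|\Psi_R(y - P\cos\theta)| \, d\theta \lesssim R \, \big|\{\theta : |y - P\cos\theta| \leq 1/R\}\big| \lesssim |\Delta|^{-1/2}.$$
If $P \leq 4/R$, this holds because the set is empty unless $|\Delta| \lesssim R^{-2}$. If $P > 4/R$, it follows by averaging $(P^2 - z^2)_+^{-1/2}$ over $|z - y| \leq 1/R$. By H\"older's inequality and \eqref{integrable}, the bad squares contribute $O(\lambda^{1/12})$ to \eqref{twosphere}.

On a good square with $\Delta < 0$ the integrand vanishes. Consider a good square with $\Delta > 0$. By Plancherel's theorem in $\theta$ and $\theta'$, it is enough to bound the $L^2$ operator norms of the kernels
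$$\int_0^{2\pi}\Psi_R(y - P\cos\theta)e^{-ij\theta} \, d\theta = 2\int \Psi(z)\cos(j\Theta_z)\Delta_z^{-1/2} \, dz, \qquad j \in \Z.$$
Here $\Theta = \arccos(y/P)$, and the subscript $z$ means that $\tau$ is replaced by $\tau - z/R$. On the square we have $\Delta_z, |\Xi_z| \geq \lambda$ for $|z| \leq 1$. The derivatives of $\Theta_z$ and $\Delta_z^{-1/2}$ up to order three are $O(\lambda^{-C})$.

If $|j| \leq R^{1/2}$, the kernel is $O(\lambda^{-C}R^{-1/2})$, because $\int \Psi = 0$. If $|j| > R^{1/2}$, we use the identity
$$\partial_r\partial_{r'}\Theta = -\frac{\Xi}{\Delta^{3/2}},$$
which follows by differentiating. Thus $|\partial_r\partial_{r'}\Theta_z| \gtrsim \lambda$ on the square. Let $T$ be the operator with kernel $e^{\pm ij\Theta_z}\Delta_z^{-1/2}$ on the square. One integration by parts bounds the kernel of $TT^*$ by
$$C\lambda^{-C}\big(1 + |j||r_1 - r_2|\big)^{-1}.$$
Taking the Hilbert--Schmidt norm, we get $\|T\| \lesssim \lambda^{-C}|j|^{-1/4}$.

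There are $O(\lambda^{-2})$ squares, so the left side of \eqref{twosphere} is $O(\lambda^{1/12} + \lambda^{-C}R^{-1/8})$, with $C$ absolute. Choosing $\lambda = R^{-1/(16C)}$ proves \eqref{twosphere}.
\end{proof}

The proof of Theorem \ref{angles} is now complete.

\subsection{Proof of Theorem \ref{cones}}

We use the classical bounds $\beta_n(s) \geq s - 1$ and $\beta_n(s) \geq \min\{s, n/2 - 1\}$, see \cite{CHL}. Let $t = s$ and $a = n/2 + 1 - s$. The lower bound in the theorem equals $n/2 - 1 + b_*$, where
$$b_* = \min\{2 - a, \ 1, \ g_n + (1-a)/2\}.$$
If $b_* \leq \max\{0,1-a\}$, it follows from the classical bounds. Otherwise every $b$ slightly smaller than $b_*$ satisfies \eqref{range}.

Let $\mu \in \cP(B(0,1))$. For $L$ between $1$ and a small multiple of $R$, apply \eqref{freq} with $u = e_n$, $p_0 = 1$ and $\rho$ comparable to $L/R$. This gives
$$\int_{\dist(\xi,R\Gamma) \leq L}|\widehat{\mu}(\xi)|^2 \, d\xi \lesssim R^{n-s}(L/R)^{a+b-1}I_s(\mu).$$
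Since $\mu$ is supported in the unit ball, $|\widehat{\mu}|^2 \lesssim_N |\widehat{\mu}|^2 * (1 + |\cdot|)^{-N}$ for every $N$. We sum over dyadic $L$, and use $|\widehat{\mu}| \leq 1$ when $L \gtrsim R$. The result is
$$R^{n-1}\int_\Gamma|\widehat{\mu}(R\xi)|^2 \, d\sigma_\Gamma(\xi) \lesssim R^{n-s-(a+b-1)}I_s(\mu).$$
Thus $\beta_n(s) \geq n/2 - 1 + b$, and we let $b \to b_*$.

The matching upper bounds come from two standard examples. The uniform probability measure on a ball of radius $c/R$ shows that $\beta_n(s) \leq s$. For $1 < s < n-1$, take the uniform probability measure on a box of dimensions $c \times cR^{-1/2} \times \dots \times cR^{-1/2} \times cR^{-1}$. Let its shortest side point along a ray of $\Gamma$ and its longest side along the normal to $\Gamma$ on that ray. Then $I_s(\mu) \lesssim R^{(s-1)/2}$, while $|\widehat{\mu}(R\xi)| \gtrsim 1$ on a subset of $\Gamma$ of measure $\gtrsim R^{-(n-2)/2}$. Hence $\beta_n(s) \leq (s+n-3)/2$. Comparing with the lower bounds gives the three equalities in the theorem.

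\section{Extensions and open questions}\label{last}

\subsection{Vertices}

Let $A \subset \R^n$ be compact, with $n \equiv 6 \pmod 8$, and let $0 < \alpha < \pi$. The points of $A$ that are not the vertex of an angle $\alpha$ in $A$ form a Borel set, and this set does not contain the angle $\alpha$. By Theorem \ref{angles}, it has dimension at most $n/2$. So every point of $A$ is a vertex of such an angle, outside a set of dimension at most $n/2$.

\subsection{Other dimensions and individual angles}

The lower bound \eqref{lower} holds in every dimension as soon as $t > n/2$. Proposition \ref{regular} holds in every even dimension $n \geq 4$ as soon as $s > n/2$. The residue of $n$ modulo $8$ enters only in \eqref{upper}, through the phase $\pi(n-2)/4$ of the Bessel function.

\begin{question}
For every $n \geq 3$, does every analytic set in $\R^n$ of dimension greater than $n/2$ contain every angle in $(0,\pi)$?
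\end{question}

The sharpness of Theorem \ref{angles}(a) comes from the right angle alone, and other angles may be easier to force.

\begin{question}
Is $C(n,\alpha) < n/2$ for $\alpha \in (0,\pi) \setminus \{\pi/2\}$ and large $n$?
\end{question}

\subsection{Conical averages}

Theorem \ref{cones} determines $\beta_5(s)$ and $\beta_6(s)$ for all $s \leq 3$. The method stops there, because it cannot give an exponent larger than $n/2$.

\begin{question}
Is $\beta_n(s) = (s+n-3)/2$ for $n \in \{5,6\}$ and $3 < s < n-1$?
\end{question}

\end{document}
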